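\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{open}{Open Question}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PPAD}{\mathsf{PPAD}}
\newcommand{\EOL}{\mathsf{EoL}}
\newcommand{\Null}{\mathsf{Null}}
\newcommand{\Pot}{\mathsf{Pot}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ba}{\bar a}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ket}[1]{|#1\rangle}

\title{On Quantum Complexity of Fixed Point Computation\\ with a Random Oracle}
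\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Finding an approximate Brouwer fixed point is complete for the class $\PPAD$. The standard unconditional lower bounds for this task hide a long path in the input. Does the task stay hard when nothing is hidden, and the instance is computed locally from uniformly random bits? Fleming et al.\ (2026) showed that it does for classical algorithms. We show that it does for quantum algorithms: \emph{$\PPAD$ is quantumly hard relative to a random oracle}. We give an explicit End of a Line instance on $n$-bit vertices, valid for every oracle, in which $2^{cn^{1/4}}$ quantum queries to a random oracle find a solution with probability at most $2^{-c\sqrt n}$.

We derive two consequences for Brouwer functions on $[0,1]^n$ with constant Lipschitz and approximation parameters.
\begin{itemize}
\item Finding an approximate fixed point can take $2^{\Omega(n^{1/4})}$ quantum queries when each value of the function is computed from $O(\sqrt n)$ bits of a uniformly random string.
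\item In the two-player model, finding an approximate fixed point of the composition of two functions can take $2^{\Omega(n^{1/4})}$ bits of classical communication when the functions are drawn \emph{independently}.
\end{itemize}
Finally, we obtain a superpolylogarithmic communication lower bound for approximate Nash equilibria of games with independent payoff matrices.
\end{abstract}

\section{Introduction}\label{sec:intro}

Brouwer's theorem guarantees fixed points, and through them Nash equilibria, but gives no efficient way of finding them. The class $\PPAD$ \cite{P94} captures this difficulty. Its defining problem is \emph{End of a Line} ($\EOL$): given the start of a path in a succinctly described graph made of paths and cycles, find another endpoint.

Exponential lower bounds for fixed points are known for queries \cite{HPV89,R16}, for quantum queries \cite{CST10}, and for communication, where Ganor, Karthik and P\'alv\"olgyi \cite{GKP19} settled a question of Roughgarden and Weinstein \cite{RW16}. These bounds rely on inputs with a global structure, such as a planted path that is shared between two players. They leave open whether fixed points are hard to find when no such structure is supplied.

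The random oracle model makes this question precise. The input is a uniformly random function $H$, and the instance must be computed from $H$ by an efficient local rule. Fleming et al.\ \cite{F26} recently proved that $\PPAD$ is hard in this model for classical algorithms. They modify a search problem of Yamakawa and Zhandry \cite{YZ24} so that it becomes total. That problem, however, was designed to be \emph{easy} for quantum algorithms, and we know of no earlier quantum lower bound for $\PPAD$ in the model. Our main result is such a bound.

\begin{theorem}\label{thm:main}
There are a constant $c>0$ and a polynomial-time oracle algorithm with the following properties for all large $n$.
\begin{enumerate}
\item For every oracle $H$, the algorithm computes the successor and predecessor functions of an $\EOL$ instance $G_H$ on $\{0,1\}^n$, using $O(\sqrt n)$ non-adaptive queries per vertex.
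\item A quantum algorithm making at most $2^{cn^{1/4}}$ queries to a uniformly random $H$ solves $G_H$ with probability at most $2^{-c\sqrt n}$.
\end{enumerate}
\end{theorem}

The theorem uses no complexity assumption, and the quantum algorithm may perform unlimited computation between its queries.

\begin{corollary}\label{cor:oracle}
With probability $1$ over a random oracle $\mathcal O$, we have $\PPAD^{\mathcal O}\not\subseteq\mathsf{FBQP}^{\mathcal O}$.
\end{corollary}

\subsection{Lower Bounds on Brouwer Problems}

We equip $[0,1]^n$ with the normalized Euclidean norm, and call $z$ an $\eps$-fixed point of $F$ if $\|F(z)-z\|_2\le\eps$. The first consequence concerns functions that read only a few bits of their description at each point, as in the Local Brouwer problem of \cite{GKP19}.

\begin{theorem}\label{thm:brouwer}
There are constants $\lambda,\eps,c>0$ such that, for all large $n$, there is a family of $\lambda$-Lipschitz functions $F_H:[0,1]^n\to[0,1]^n$, indexed by all binary strings $H$ of some length, with the following properties.
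\begin{enumerate}
\item $F_H(z)$ is determined by $z$ and by $O(\sqrt n)$ bits of $H$ whose positions depend only on $z$.
\item A quantum algorithm making at most $2^{cn^{1/4}}$ queries to a uniformly random $H$ finds an $\eps$-fixed point of $F_H$ with probability at most $2^{-c\sqrt n}$.
\end{enumerate}
\end{theorem}

In the \emph{Composition Brouwer problem} \cite{RW16,GKP19}, player $A$ holds a Lipschitz function $f_A$, player $B$ holds a Lipschitz function $f_B$, and they seek an $\eps$-fixed point of $f_B\circ f_A$. Its worst-case communication complexity is $2^{\Theta(n)}$ \cite{GKP19}. We show that it stays superpolynomial when neither input carries any information about the other.

\begin{theorem}\label{thm:comp}
There are constants $\lambda,\eps>0$ such that, for all large $n$, there are distributions $\mu_A,\mu_B$ on $\lambda$-Lipschitz functions from $[0,1]^n$ to $[0,1]^n$ for which the following holds. A randomized protocol that finds an $\eps$-fixed point of $f_B\circ f_A$ with probability at least $1/2$, for $(f_A,f_B)\sim\mu_A\times\mu_B$, communicates $2^{\Omega(n^{1/4})}$ bits.
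\end{theorem}

Theorem~\ref{thm:comp} is about classical protocols. Its proof uses only the classical case of Theorem~\ref{thm:main}, together with known lifting and embedding ideas.

\subsection{Nash Equilibrium}

Communication lower bounds for approximate Nash equilibria \cite{BR17,GR18} are usually read as saying that uncoupled dynamics cannot converge quickly. The hard games in these works have correlated payoff matrices. Correlation turns out not to be needed for a superpolylogarithmic bound.

\begin{corollary}\label{cor:nash}
There is a constant $\delta>0$ such that, for all large $N$, there is a distribution on $N\times N$ games whose two payoff matrices are independent and on which finding a $\delta$-Nash equilibrium with probability at least $1/2$ takes $2^{\Omega((\log N)^{1/4})}$ bits of communication.
\end{corollary}

\subsection{Proof Outline}

As in \cite{YZ24,F26}, we hash each symbol of a codeword and ask for a codeword whose hash values form a rare pattern. The code, the pattern and the analysis are chosen as follows.

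\begin{enumerate}
\item \emph{The problem.} Fix $O(k)$ well-spread vectors $a_i\in\F^k$ and put $\ba_i=(1,a_i)$. A codeword is a \emph{symmetric matrix} $X$, and its $i$th symbol is $X\ba_i$. We ask for $X\ne0$ with $\sum_iH(i,X\ba_i)\,a_i=0$.
\item \emph{Totality.} The parity $\ip{u}{\sum_iH(i,X\ba_i)a_i}$ reads only the symbols with $\ip{u}{a_i}=1$. Adding the rank-one matrix $(1,u)(1,u)^{\mathsf T}$ to $X$ preserves exactly these symbols and flips the corner entry of $X$. This gives a sign-reversing involution, and hence an $\EOL$ instance.
\item \emph{Hardness.} A state reached with few quantum queries is a superposition of small sets $S$ of oracle positions. The usual argument bounds the number of codewords that have many symbols in $S$. It fails here, because the involution gives each matrix $2^k$ partners that share about half of its symbols. We instead define when $S$ \emph{identifies} $X$. The test of whether $X$ is a solution mixes exponentially many sets, and we show that almost all of them identify $X$. By the symmetry of $X$, one set identifies only quasi-polynomially many matrices. These two facts bound the progress made by a query.
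\end{enumerate}

\subsection{Related Works}

\noindent\textbf{Random Oracles.} Bitansky and Gerichter \cite{BG20} proved that $\mathsf{PLS}$ is hard for classical algorithms relative to a random oracle. The closest earlier result to ours is the classical hardness of $\PPAD$ in \cite{F26}. Our quantum analysis uses the Fourier view of a random oracle due to Zhandry \cite{Z19}. Identifying a matrix from a few sampled rows is an idea from the list decoding of tensor codes \cite{GGR11}.

\smallskip
\noindent\textbf{Computational Complexity.} Average-case hardness of $\PPAD$ is known under cryptographic assumptions, including obfuscation \cite{BPR15} and subexponential hardness of learning with errors \cite{JKKZ21}. Choudhuri et al.\ \cite{C19} obtain it from the hardness of $\#\mathsf P$ and the soundness of the Fiat--Shamir transformation. Rosen, Segev and Shahaf \cite{RSS17} prove barriers for black-box constructions whose instances have few solutions.

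\smallskip
\noindent\textbf{Communication Complexity.} G\"o\"os, Gur, Jain and Li \cite{GGJL24} prove a classical lower bound under a product distribution for a two-player version of the Yamakawa--Zhandry problem. Our embedding of paths into Brouwer functions is a variant of those in \cite{HPV89,R16}. The use of a Lipschitz extension to define the function of player $B$ follows \cite{GKP19}.

\subsection{Organization of the Paper}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:problem} introduces the search problem and reduces it to $\EOL$. Section~\ref{sec:lb} proves the quantum lower bound, Theorem~\ref{thm:main} and Corollary~\ref{cor:oracle}. Section~\ref{sec:brouwer} proves the results on Brouwer functions and games.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$. Inner products of binary vectors are taken over $\F$, and $\sd$ denotes symmetric difference.

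\begin{definition}[End of a Line]
An $\EOL$ instance is a directed graph on $\{0,1\}^n$ with all in-degrees and out-degrees at most $1$, in which $0^n$ has a successor and no predecessor. A solution, or \emph{end}, is a vertex other than $0^n$ with exactly one incident edge.
\end{definition}

If the successor and predecessor functions are computable in polynomial time with an oracle $\mathcal O$, then finding an end is in $\PPAD^{\mathcal O}$.

A quantum query to $H:\cP\to\F$ maps $\ket{x}$ to $(-1)^{H(x)}\ket{x}$, where $x\in\cP\cup\{\bot\}$ and $H(\bot)=0$. This is equivalent to the usual query that adds $H(x)$ to an answer bit. Success probabilities are taken over $H$ and over the algorithm's measurements.

\begin{proposition}[Naor and Naor \cite{NN93}]\label{prop:bias}
Given $k$, one can compute in time polynomial in $k$ a list $a_1,\dots,a_D\in\F^k$ with $D=O(k)$ such that $\left|\sum_i(-1)^{\ip{u}{a_i}}\right|\le D/100$ for all $u\neq0$.
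\end{proposition}

We fix such a list. Expanding the indicator of an affine subspace $W\subseteq\F^k$ of codimension $t$ in characters gives
\begin{equation}\label{eq:bias}
\left|\frac{|\{i:a_i\in W\}|}{D}-2^{-t}\right|\le\frac1{100}.
\end{equation}
We index the coordinates of $\F^{k+1}$ by $0,\dots,k$. For $a\in\F^k$ we write $\ba=(1,a)$, and we put $e_0=(1,0,\dots,0)$.

\section{The Null Matrix Problem}\label{sec:problem}

Let $\cP=[D]\times(\F^{k+1}\setminus\{0\})$ be the set of oracle positions. Given $H:\cP\to\F$, we extend it by setting $H(i,0)=0$ for all $i$. Throughout, $X$ denotes a symmetric $(k+1)\times(k+1)$ matrix over $\F$, with arbitrary diagonal. Define
\[
A_H(X)=\{i\in[D]:H(i,X\ba_i)=1\},\qquad \sigma_H(X)=\sum_{i\in A_H(X)}a_i .
\]

\begin{definition}[Null Matrix Problem]
In the problem $\Null_k$ we are given query access to $H$ and must output a symmetric matrix $X\ne0$ with $\sigma_H(X)=0$.
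\end{definition}

For $u\in\F^k$ let $Z_u=\bar u\bar u^{\mathsf T}$. Since $Z_u\ba_i=(1+\ip{u}{a_i})\,\bar u$, we have
\begin{equation}\label{eq:shift}
(Z_u)_{00}=1,\qquad\text{and}\qquad Z_u\ba_i=0\ \text{ whenever }\ \ip{u}{a_i}=1.
\end{equation}

\begin{proposition}\label{prop:alt}
For every $I\subseteq[D]$, exactly one of the following exists:
\begin{enumerate}
\item[(a)] a set $E\subseteq I$ of odd size with $\sum_{i\in E}a_i=0$;
\item[(b)] a vector $u\in\F^k$ with $\ip{u}{a_i}=1$ for all $i\in I$.
\end{enumerate}
\end{proposition}
\begin{proof}
The linear system in (b) is unsolvable if and only if some of its equations add up to $0=1$.
\end{proof}

Let $E(I)$ or $u(I)$ be the witness found by a fixed Gaussian elimination procedure. The next reduction is an instance of the involution principle of Garsia and Milne \cite{GM81}.

\begin{theorem}\label{thm:ppad}
Let $n_k=(k+1)(k+2)/2+2D$. For every $H$ there is an $\EOL$ instance $G_H$ on $\{0,1\}^{n_k}$ with the following properties.
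\begin{enumerate}
\item Each vertex encodes a triple $(X,I,K)$ with $I,K\subseteq[D]$. Its successor and predecessor are computable in polynomial time from the vertex and the bits $H(i,X\ba_i)$, $i\in[D]$.
\item If $(X,I,K)$ is an end, then $X$ solves $\Null_k$.
\item $G_H$ has no cycles of length $1$ or $2$.
\end{enumerate}
\end{theorem}
\begin{proof}
Call a triple $(X,I,K)$ \emph{valid} if $K\subseteq I\subseteq A_H(X)$ and $\sum_{i\in K}a_i=0$. Its \emph{sign} is $(-1)^{X_{00}+|I\setminus K|}$. We define two involutions on valid triples.

If $K\ne A_H(X)$, let $i$ be the least element of $A_H(X)\setminus K$ and put
\[\alpha(X,I,K)=(X,I\sd\{i\},K).\]
This triple is valid and has the opposite sign. If $K=A_H(X)$, let $\alpha$ fix the triple. In this case $I=K$ and $\sigma_H(X)=0$.

According to the two cases of Proposition~\ref{prop:alt} for $I$, put
\[
\beta(X,I,K)=\begin{cases}(X,\ I,\ K\sd E(I))&\text{in case (a),}\\ (X+Z_{u(I)},\ I,\ K)&\text{in case (b).}\end{cases}
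\]
In case (a) the new triple is valid because $E(I)\subseteq I$ has sum zero, and its sign is reversed because $|E(I)|$ is odd. In case (b), equation \eqref{eq:shift} shows that $X\ba_i$ is unchanged for all $i\in I$ and that $X_{00}$ is flipped. So again the triple is valid and its sign is reversed. As $\beta$ preserves $I$, it is an involution without fixed points.

Draw an edge from each positive valid triple $v$ to $\beta(v)$, and from each negative valid triple $v$ to $\alpha(v)$ if $\alpha(v)\ne v$. Invalid triples are isolated. All in-degrees and out-degrees are at most $1$, and the vertices with exactly one incident edge are the fixed points of $\alpha$.

Since $A_H(0)=\emptyset$, the only valid triple with $X=0$ is $(0,\emptyset,\emptyset)$, which we encode by $0^{n_k}$. It is positive and fixed by $\alpha$, so it has a successor and no predecessor. Every other fixed point of $\alpha$ has $X\ne0$ and $\sigma_H(X)=0$. This proves item 2. Item 1 is immediate from the definitions. Item 3 holds because every edge reverses the sign, and $\alpha$-edges change $I$ while $\beta$-edges do not.
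\end{proof}

\section{Lower Bound on the Null Matrix Problem}\label{sec:lb}

In this section we prove the following bound.

\begin{theorem}\label{thm:lb}
Let $M=Q+D$. A quantum algorithm making $Q$ queries to a uniformly random $H$ solves $\Null_k$ with probability at most
\[M^{7\log M+O(1)}\cdot2^{-k}.\]
In particular, if $k$ is large and $Q\le2^{\sqrt k/4}$, this probability is at most $2^{-k/2}$.
\end{theorem}

All matrices $X$ in this section are symmetric and nonzero.

\subsection{Classes of Sets of Positions}

For $S\subseteq\cP$ let $\chi_S(H)=(-1)^{\sum_{x\in S}H(x)}$. For $u\in\F^k$ let
\[J_u^X=\{(i,X\ba_i):X\ba_i\ne0,\ \ip{u}{a_i}=1\}\subseteq\cP.\]
Then $J^X_u\sd J^X_{u'}=J^X_{u+u'}$ and $(-1)^{\ip{u}{\sigma_H(X)}}=\chi_{J^X_u}(H)$. Hence
\begin{equation}\label{eq:indicator}
\mathbf 1[\sigma_H(X)=0]=2^{-k}\sum_{u\in\F^k}\chi_{J_u^X}(H).
\end{equation}
The \emph{$X$-class} of $S$ is $\{S\sd J_u^X:u\in\F^k\}$. For each $X$, the $X$-classes partition the subsets of $\cP$.

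\begin{proposition}\label{prop:pair}
Let $d=(d_0,d')\in\F^{k+1}$ be nonzero and let $v\in\F^k\setminus\{0,d'\}$. Then more than $D/5$ indices $j$ satisfy $\ip{d}{\ba_j}=\ip{v}{a_j}=1$.
\end{proposition}
\begin{proof}
The equations $d_0+\ip{d'}{a}=1$ and $\ip va=1$ define an affine subspace of codimension $1$ if $d'=0$, and of codimension $2$ otherwise. Apply \eqref{eq:bias}.
\end{proof}

\begin{proposition}\label{prop:size}
Every $X$-class has at least $2^{k-1}$ members.
\end{proposition}
\begin{proof}
Let $d=(d_0,d')$ be a nonzero row of $X$. If $\ip{d}{\ba_j}=1$ then $X\ba_j\neq0$. By Proposition~\ref{prop:pair}, $J_v^X\ne\emptyset$ for $v\notin\{0,d'\}$. So the linear map $u\mapsto J_u^X$ has a kernel of size at most $2$.
\end{proof}

\subsection{Identifying a Matrix}

For $S\subseteq\cP$ let $S^+=S\cup([D]\times\{0\})$. Call a pair $(i,r)\in S^+$ \emph{correct} for $X$ if $r=X\ba_i$, and \emph{incorrect} otherwise. Let
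\begin{align*}
T(S,X)&=\{j\in[D]:(j,X\ba_j)\in S^+\},\\
\Delta(S,X)&=\{e_0\}\cup\{r+X\ba_i:(i,r)\in S^+\text{ is incorrect for }X\}.
\end{align*}
All vectors in $\Delta(S,X)$ are nonzero.

\begin{definition}\label{def:id}
$S$ \emph{identifies} $X$ if, for every $d\in\Delta(S,X)$, at least $D/10$ indices $j\in T(S,X)$ satisfy $\ip{d}{\ba_j}=1$.
\end{definition}

Informally, $S^+$ has many correct pairs, and each incorrect pair is contradicted by many of them. Put
\[\Lambda=2(M+1),\qquad m=\lceil7\log M\rceil,\qquad L=2^9M^m.\]

\begin{lemma}\label{lem:most}
If an $X$-class contains a set of size at most $Q$, then at most $\Lambda$ of its members fail to identify $X$.
\end{lemma}
\begin{proof}
Let $S$ be a member with $|S|\le Q$. Replacing $S$ by $S\sd J_u^X$ changes only correct pairs. So all members have the same set $\Delta=\Delta(S,X)$, and $|\Delta|\le M+1$. Write $T_u=T(S\sd J_u^X,X)$.

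Fix $d=(d_0,d')\in\Delta$. Call $u$ \emph{bad} if fewer than $D/10$ indices $j\in T_u$ have $\ip{d}{\ba_j}=1$. Suppose that $u$ and $u'$ are both bad. Every $j$ with $\ip{u+u'}{a_j}=1$ lies in $T_u\cup T_{u'}$: it lies in both sets if $X\ba_j=0$, and in exactly one otherwise. Hence fewer than $D/5$ indices satisfy $\ip{d}{\ba_j}=\ip{u+u'}{a_j}=1$. Proposition~\ref{prop:pair} gives $u+u'\in\{0,d'\}$. So at most two vectors $u$ are bad for each $d\in\Delta$.
\end{proof}

\begin{lemma}\label{lem:few}
A set $S$ of size at most $Q$ identifies at most $L$ matrices.
\end{lemma}
\begin{proof}
Suppose that $S$ identifies $X$, and let $T=T(S,X)$. The condition for $d=e_0$ gives $|T|\ge D/10$.

Choose $j_1,\dots,j_m\in T$ independently and uniformly. For an incorrect pair $(i,r)$, the probability that $\ip{r+X\ba_i}{\ba_{j_\ell}}=0$ for all $\ell$ is at most $0.9^m<1/M$. There are at most $M$ incorrect pairs, so for some choice of $j_1,\dots,j_m$ this happens to none of them. Fix such a choice and let $r_\ell=X\ba_{j_\ell}$. We call $((j_\ell,r_\ell))_{\ell\le m}\in(S^+)^m$ the \emph{hint} of $X$.

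Because $X$ is symmetric, $\ip{X\ba_i}{\ba_{j_\ell}}=\ip{\ba_i}{r_\ell}$. So a pair $(i,r)\in S^+$ is correct for $X$ if and only if
\[\ip{r}{\ba_{j_\ell}}=\ip{\ba_i}{r_\ell}\qquad\text{for all }\ell\le m.\]
Thus the hint determines $T$ and the vectors $X\ba_j$ for all $j\in T$.

Let $X'$ be another matrix identified by $S$ with the same hint. Every row of $X+X'$, and by symmetry every column, lies in
\[V=\{d\in\F^{k+1}:\ip{d}{\ba_j}=0\text{ for all }j\in T\}.\]
Let $t=\dim V$. The points $a_j$ with $j\in T$ satisfy $t$ independent affine equations, so they lie in an affine subspace of codimension $t$. By \eqref{eq:bias}, $1/10\le2^{-t}+1/100$, and therefore $t\le3$. Matrices with all rows and columns in $V$ form a space of dimension $t^2\le9$. So each of the at most $M^m$ hints belongs to at most $2^9$ matrices.
\end{proof}

\subsection{Progress of a Quantum Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
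Defer all measurements to the end, and keep $H$ in an additional register that starts in the uniform superposition. This does not change the joint distribution of $H$ and the output. The register has the orthonormal basis
\[\ket S=2^{-|\cP|/2}\sum_H\chi_S(H)\ket H,\qquad S\subseteq\cP,\]
and starts in $\ket\emptyset$. When the query register holds $x\in\cP$, a query applies $U_x:\ket S\mapsto\ket{S\sd\{x\}}$. We put $U_\bot=\mathrm{Id}$. After $t$ queries, the state is supported on sets of size at most $t$.

We use two projectors on the oracle register. Let $R_X$ project onto the span of those $\ket S$ for which $S$ identifies $X$. Let $\Pi_X$ project onto the span of those $\ket H$ with $\sigma_H(X)=0$. Both $\Pi_X$ and $U_x$ are diagonal in the basis $\ket H$, so they commute. By \eqref{eq:indicator},
\[\Pi_X\ket S=2^{-k}\sum_u\ket{S\sd J_u^X},\]
that is, $\Pi_X$ averages over each $X$-class. Proposition~\ref{prop:size} and the Cauchy--Schwarz inequality give the following. If a vector $\phi$ in the joint space is supported on at most $s$ members of each $X$-class, then
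\begin{equation}\label{eq:sparse}
\|\Pi_X\phi\|^2\le s\,2^{1-k}\,\|\phi\|^2.
\end{equation}

For a joint state $\psi$ define
\[\Pot(\psi)=\Big(\sum_X\|\Pi_XR_X\psi\|^2\Big)^{1/2},\qquad\text{and let}\quad \rho=\left(8\Lambda L\,2^{-k}\right)^{1/2}.\]
Unitaries on the algorithm's own registers do not change $\Pot$.

\smallskip
\emph{The initial state.} By Lemma~\ref{lem:few} for $S=\emptyset$ and \eqref{eq:sparse} with $s=1$, the initial potential is at most $(L2^{1-k})^{1/2}\le\rho/2$.

\smallskip
\emph{One query.} Let $\psi=\sum_x\ket x\psi_x$ be the state before a query, decomposed according to the query register, and let $\psi'$ be the state after it. Put $R_X^x=U_xR_XU_x$. Since $U_x$ is unitary and commutes with $\Pi_X$,
\[\Pot(\psi')^2=\sum_{x,X}\|\Pi_XR_XU_x\psi_x\|^2=\sum_{x,X}\|\Pi_XR^x_X\psi_x\|^2.\]
Let $\phi_{x,X}=(R_X^x-R_X)\psi_x$. The triangle inequality in the direct sum over $(x,X)$ gives
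\[\Pot(\psi')\le\Pot(\psi)+\Big(\sum_{x,X}\|\Pi_X\phi_{x,X}\|^2\Big)^{1/2}.\]
We have $\phi_{\bot,X}=0$. For $x\in\cP$, the vector $\phi_{x,X}$ is, up to signs, the part of $\psi_x$ on those sets $S$ for which exactly one of $S$ and $S\sd\{x\}$ identifies $X$. Both of these sets have size at most $Q$, and $S\mapsto S\sd\{x\}$ maps $X$-classes to $X$-classes. By Lemma~\ref{lem:most}, $\phi_{x,X}$ is supported on at most $2\Lambda$ members of each $X$-class. By Lemma~\ref{lem:few}, each $S$ contributes to $\phi_{x,X}$ for at most $2L$ matrices $X$. Using \eqref{eq:sparse},
\[\sum_{x,X}\|\Pi_X\phi_{x,X}\|^2\le2\Lambda\,2^{1-k}\sum_{x,X}\|\phi_{x,X}\|^2\le2\Lambda\,2^{1-k}\cdot2L\sum_x\|\psi_x\|^2=\rho^2.\]
So a query raises the potential by at most $\rho$.

\smallskip
\emph{The final state.} Let $\psi$ be the final state, and let $\psi^X$ be its component with $X$ in the output register. The success probability is $p=\sum_X\|\Pi_X\psi^X\|^2$, so
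\[\sqrt p\le\Big(\sum_X\|\Pi_XR_X\psi^X\|^2\Big)^{1/2}+\Big(\sum_X\|\Pi_X(\mathrm{Id}-R_X)\psi^X\|^2\Big)^{1/2}.\]
The first term is at most $\Pot(\psi)\le(Q+\frac12)\rho$. By Lemma~\ref{lem:most} and \eqref{eq:sparse}, the second is at most $(\Lambda2^{1-k})^{1/2}\le\rho/2$. Hence
\[p\le8(Q+1)^2\Lambda L\,2^{-k}=M^{7\log M+O(1)}\,2^{-k}.\]
If $Q\le2^{\sqrt k/4}$ and $k$ is large, the right side is at most $2^{7k/16+O(\sqrt k)-k}\le2^{-k/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the largest $k$ with $n_k\le n$, so that $k=\Theta(\sqrt n)$. Pad the graph of Theorem~\ref{thm:ppad} with isolated vertices and apply Theorem~\ref{thm:lb}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:oracle}]
Read the functions $H$ for different $k$ from disjoint parts of $\mathcal O$. The problem of finding an end of $G_H$ on input $1^k$ is in $\PPAD^{\mathcal O}$ for every $\mathcal O$. Fix a polynomial-time quantum algorithm. Conditioning on the rest of $\mathcal O$ and applying Theorem~\ref{thm:lb}, its expected success probability on $1^k$ is at most $2^{-k/2}$ for large $k$. By Markov's inequality, its success probability exceeds $2^{-k/4}$ for at most a $2^{-k/4}$ fraction of oracles. By the Borel--Cantelli lemma, almost surely this happens for only finitely many $k$. There are countably many algorithms, so the claim follows.
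\end{proof}

\section{Lower Bound on Brouwer Problems}\label{sec:brouwer}

The reduction from Local Brouwer to Composition Brouwer in \cite{GKP19} increases the dimension by a factor exponential in the number of bits read at a point. That number is not constant here, so we give a direct embedding.

\subsection{From Paths to Brouwer Functions}

For a finite set $V$, let $\cK(V)$ be the set of vectors in $[0,1]^V$ with at most two nonzero coordinates, with the max norm. In this section $e_v$ is the unit vector of $v\in V$, and $o$ is the vertex $0\cdots0$.

\begin{lemma}\label{lem:cone}
There are absolute constants $c_0,C>0$ such that every $\EOL$ instance $G$ on a vertex set $V$, with no cycles of length $1$ or $2$, has a $C$-Lipschitz map $\Phi_G:\cK(V)\to\cK(V)$ with the following properties.
\begin{enumerate}
\item $\Phi_G(x)$ depends only on $x$ and on the successors and predecessors of the vertices in its support.
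\item If $\|\Phi_G(x)-x\|_\infty<c_0$, then $x\neq0$ and every vertex at which $x$ is largest is an end of $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a non-isolated vertex $u$ with successor $u^+$ and predecessor $u^-$, and for $0\le s\le2$, put
\[\gamma_u(\pm s)=\min(1,2-s)\,e_u+\min(1,s)\,e_{u^\pm}.\]
If $u^\pm$ does not exist, put $\gamma_u(\pm s)=e_u$ instead. For an isolated $u$, let $\gamma_u$ be identically zero.

Let $x$ be supported on $\{u,v\}$ with $x_u\ge x_v$. If $v=u^\pm$, put $h=x_u$ and $s=\pm x_v/x_u$, so that $x=h\gamma_u(s)$. Otherwise put $h=x_u-x_v$ and $s=0$. For $x=0$ put $h=s=0$. Define
\[
\Psi(x)=\begin{cases}(1-4h)\,e_o&\text{if }0\le h\le\frac14,\\[2pt]
(4h-1)\,\gamma_u(s-\frac12)&\text{if }\frac14\le h\le\frac12,\\[2pt]
\gamma_u\big(s+\min(4h-\frac52,\frac12)\big)&\text{if }\frac12\le h\le1.\end{cases}
\]
Let $\Phi_G(x)=\Psi(x)$, except that when $u=o$ we raise the coordinate $o$, if necessary, to $\min(1,16(x_u-x_v))$. The support of $\Phi_G(x)$ is contained in a vertex or an edge of $G$, and item 1 is clear.

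The map is $O(1)$-Lipschitz on each triangle $\{1\ge x_u\ge x_v\ge0\}$, because $s$ is used only when $h\ge\frac14$. The definitions agree where $x_v=0$. They also agree where $x_u=x_v$. There the raise has no effect, and either $h=0$ or the two vertices are adjacent, say $v=u^+$, with $\gamma_u(1+t)=\gamma_v(-1+t)$ for $|t|\le\frac12$. Any $x,x'\in\cK(V)$ are joined through their coordinatewise minimum by a path in $\cK(V)$ of length at most $2\|x-x'\|_\infty$. So $\Phi_G$ is $O(1)$-Lipschitz.

Next we show that $\Phi_G(x)\neq x$ when $u$ is not an end. Suppose that $\Phi_G(x)=x$. Then $x$ is supported on a vertex or an edge, so $h=\|x\|_\infty$.
\begin{itemize}
\item If $h\le\frac14$, then $\Phi_G(x)$ is a multiple of $e_o$, so $x=he_o$. But then $\Phi_G(x)_o=\max(1-4h,\min(1,16h))>h$.
\item If $h>\frac14$ and $u$ is isolated, then $\Phi_G(x)=0$.
\item If $\frac12\le h<1$ and $u$ is not isolated, then $\|\Phi_G(x)\|_\infty=1>h$.
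\item If $\frac14<h<\frac12$ or $h=1$, and $u$ has two neighbors, then $\Phi_G(x)$ is a multiple of $\gamma_u(s-\frac12)$ or of $\gamma_u(s+\frac12)$. Neither is proportional to $\gamma_u(s)$.
\item Let $u=o$, so that $x=(h,hs)$ on the coordinates $(o,o^+)$. Suppose that $\frac14<h<\frac12$. If $s\le\frac12$, the first coordinate of $\Phi_G(x)$ is $1$. If $s>\frac12$, the second is at most $s-\frac12$ times the first. Suppose that $h=1$. Then the second coordinate is $\min(1,s+\frac12)$, which forces $s=1$, and then the first is $\frac12$.
\end{itemize}
Each case is a contradiction.

Finally, on a closed triangle the continuous function $\|\Phi_G(x)-x\|_\infty$ of $(x_u,x_v)$ is determined by which of $u,v,u^+,u^-,o$ exist and which coincide. There are finitely many such patterns. Compactness gives a uniform lower bound $c_0>0$ over all triangles in which $u$ is not an end, and item 2 follows.
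\end{proof}

Fix $\eps=\min(c_0/20,1/10)$. By Hoeffding's inequality there is a constant $c_1>0$ such that, for every set $V$ with $|V|\le2^{c_1n}$, there are vectors $b_v\in\{\pm1\}^n$, $v\in V$, with $|b_v\cdot b_w|\le\eps n$ for $v\ne w$. Define $\Enc_V:\cK(V)\to[0,1]^n$ and $\Dec_V:[0,1]^n\to\cK(V)$ by
\[\Enc_V(x)=\tfrac12\mathbf 1+\tfrac14\sum_vx_vb_v,\qquad \Dec_V(z)_v=\min(1,\max(0,t_v-\theta)).\]
Here $t_v=\frac4n(z-\frac12\mathbf 1)\cdot b_v$, and $\theta$ is the maximum of $0$ and the third largest $t_v$.

\begin{proposition}\label{prop:enc}
$\Dec_V$ is $8$-Lipschitz, and for all $x,x'\in\cK(V)$,
\[\tfrac18\|x-x'\|_\infty\le\|\Enc_V(x)-\Enc_V(x')\|_2\le\|x-x'\|_\infty,\qquad\|\Dec_V(\Enc_V(x))-x\|_\infty\le4\eps.\]
\end{proposition}
\begin{proof}
Each $t_v$, and hence $\theta$, is $4$-Lipschitz in $z$. The vector $x-x'$ has at most four nonzero coordinates, which gives the upper bound on the distance. For the lower bound, take the inner product with $b_v$, where $|x_v-x'_v|$ is largest, and use $1-3\eps\ge\frac12$. For $z=\Enc_V(x)$ we have $|t_v-x_v|\le2\eps$ and $\theta\le2\eps$.
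\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:brouwer}]
Let $k=\lfloor c_2\sqrt n\rfloor$ for a small constant $c_2>0$, so that $V=\{0,1\}^{n_k}$ has size at most $2^{c_1n}$. Put
\[F_H=\Enc_V\circ\Phi_{G_H}\circ\Dec_V.\]
This function is $8C$-Lipschitz. Its value at $z$ depends on at most $2D$ bits of $H$, namely those read by the vertices in the support of $\Dec_V(z)$.

Let $z$ be an $\eps$-fixed point and let $x=\Dec_V(z)$. By Proposition~\ref{prop:enc},
\[\|\Phi_{G_H}(x)-x\|_\infty\le4\eps+\|\Dec_V(F_H(z))-\Dec_V(z)\|_\infty\le12\eps<c_0.\]
So $x$ is largest at an end of $G_H$, and $z$ yields a solution of $\Null_k$ without further queries. Now apply Theorem~\ref{thm:lb}.
\end{proof}

\subsection{Composition with Independent Inputs}

Let $\ell=|\cP|^{256}$. Player $A$ holds a pointer $p_x\in[\ell]$ and player $B$ holds a table $y_x:[\ell]\to\F$ for each $x\in\cP$. Together they define the oracle $H_{p,y}(x)=y_x(p_x)$. We use the following simulation theorem.

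\begin{theorem}[G\"o\"os, Pitassi and Watson \cite{GPW17}]\label{thm:gpw}
For every deterministic protocol on inputs $(p,y)$ that communicates $q$ bits, there is a randomized decision tree making $O(q)$ queries with the following property. On every input $H$, its output is within statistical distance $o(1)$, as $|\cP|\to\infty$, of the transcript of the protocol on a uniformly random pair $(p,y)$ with $H_{p,y}=H$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
For a vertex $v=(X,I,K)$, let its \emph{label} $p(v)$ be the list of pointers at the positions $(i,X\ba_i)$ with $X\ba_i\ne0$. A label has $O(k^2)$ bits. The vertex, its label and $y$ determine the successor and predecessor of $v$ in $G_{p,y}:=G_{H_{p,y}}$. Let $W$ be the set of all labeled vertices. Decreasing $c_2$ if necessary, we have $|W|\le2^{c_1n}$. For $x\in\cK(V)$, let $x^p\in\cK(W)$ put weight $x_v$ on $(v,p(v))$ for each $v$.

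Player $A$ takes the $8$-Lipschitz function
\[f_A(z)=\Enc_W\big(\Dec_V(z)^p\big).\]
Player $B$ first defines, for all $x\in\cK(V)$ and all possible inputs $p$ of player $A$,
\[g_B\big(\Enc_W(x^p)\big)=\Enc_V\big(\Phi_{G_{p,y}}(x)\big).\]
We check that $g_B$ is well defined and Lipschitz. Take two pairs $(x,p)$ and $(\tilde x,\tilde p)$, and let $\eta=\|x^p-\tilde x^{\tilde p}\|_\infty$. Obtain $x^*$ from $x$ by zeroing the coordinates $v$ with $p(v)\ne\tilde p(v)$. Then $x^*$ is within $\eta$ of both $x$ and $\tilde x$. By item 1 of Lemma~\ref{lem:cone}, $\Phi_{G_{p,y}}(x^*)=\Phi_{G_{\tilde p,y}}(x^*)$. Hence
\[\|\Phi_{G_{p,y}}(x)-\Phi_{G_{\tilde p,y}}(\tilde x)\|_\infty\le2C\eta.\]
By Proposition~\ref{prop:enc}, $g_B$ is well defined and $16C$-Lipschitz. Kirszbraun's theorem \cite{K34} extends a Lipschitz map between subsets of Euclidean spaces to the whole space with the same constant. Let $f_B$ be such an extension of $g_B$, clipped coordinatewise to $[0,1]$.

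Now $f_A$ depends only on $p$, $f_B$ depends only on $y$, and $f_B\circ f_A=F_{H_{p,y}}$. Let $\mu_A$ and $\mu_B$ be the distributions of $f_A$ and $f_B$ for uniform $p$ and $y$.

Suppose that a protocol with $q$ bits succeeds with probability at least $1/2$, and fix its randomness so that it still does. With $O(n)$ more bits, a player who knows the fixed point announces the resulting solution of $\Null_k$. For uniform independent $p$ and $y$, the oracle $H_{p,y}$ is uniform, and given its value the pair $(p,y)$ is uniform among the consistent pairs. Theorem~\ref{thm:gpw} therefore gives an algorithm with $O(q+n)$ queries that solves $\Null_k$ on a uniform oracle with probability at least $1/2-o(1)$. By Theorem~\ref{thm:lb}, $q=2^{\Omega(\sqrt k)}=2^{\Omega(n^{1/4})}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nash}]
We use the imitation game of \cite{RW16}. Both players choose a point of a grid in $[0,1]^n$ that comes within distance $\sqrt\delta$ of every point of the cube. The grid has $2^{O(n)}$ points. We take $n=\Theta(\log N)$ and duplicate actions to get exactly $N$ of them. If $A$ plays $w$ and $B$ plays $z$, their payoffs are $1-\|w-f_A(z)\|_2^2$ and $1-\|z-f_B(w)\|_2^2$, respectively. For $(f_A,f_B)\sim\mu_A\times\mu_B$, the two payoff matrices are independent.

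Consider a $\delta$-Nash equilibrium, and let $w^*=\E f_A(z)$, $z^*=\E f_B(w)$ and $\bar z=\E z$. The expected payoff of an action $w$ is a constant minus $\|w-w^*\|_2^2$. So $\E\|w-w^*\|_2^2\le\xi^2$, where $\xi=\sqrt{2\delta}$, and likewise $\E\|z-z^*\|_2^2\le\xi^2$. Consequently
\[\|\bar z-z^*\|_2\le\xi,\qquad\|z^*-f_B(w^*)\|_2\le\lambda\xi,\qquad\|w^*-f_A(\bar z)\|_2\le\lambda\xi.\]
Thus $\bar z$, which player $B$ knows, is a $(1+\lambda+\lambda^2)\xi$-fixed point of $f_B\circ f_A$. For a small enough constant $\delta$, Theorem~\ref{thm:comp} applies.
\end{proof}

\section{Conclusion}

We showed that $\PPAD$ is hard for quantum algorithms relative to a random oracle (Theorem~\ref{thm:main}), and that the hardness carries over to Brouwer functions with constant parameters (Theorem~\ref{thm:brouwer}). We also showed that two players need superpolynomial communication to find an approximate fixed point even when their inputs are independent (Theorem~\ref{thm:comp}).

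The last result does not cover quantum protocols, because the simulation theorem we use is classical.

\begin{open}
Does the Composition Brouwer problem need $2^{n^{\Omega(1)}}$ qubits of communication under some product distribution?
\end{open}

Our bounds are also subexponential, whereas the worst-case bounds are exponential. We do not know whether this loss is necessary.

\begin{open}
What is the largest exponent that can replace $1/4$ in Theorems~\ref{thm:main} and~\ref{thm:comp}? In particular, can independent inputs force $2^{\Omega(n)}$ bits of communication?
\end{open}

\begin{thebibliography}{JKKZ21}

\bibitem[BG20]{BG20} N.~Bitansky and I.~Gerichter. On the cryptographic hardness of local search. In \emph{ITCS}, 2020.

\bibitem[BPR15]{BPR15} N.~Bitansky, O.~Paneth, and A.~Rosen. On the cryptographic hardness of finding a Nash equilibrium. In \emph{FOCS}, 2015.

\bibitem[BR17]{BR17} Y.~Babichenko and A.~Rubinstein. Communication complexity of approximate Nash equilibria. In \emph{STOC}, 2017.

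\bibitem[CHK+19]{C19} A.~R. Choudhuri, P.~Hub\'a\v{c}ek, C.~Kamath, K.~Pietrzak, A.~Rosen, and G.~N. Rothblum. Finding a Nash equilibrium is no easier than breaking Fiat--Shamir. In \emph{STOC}, 2019.

\bibitem[CST10]{CST10} X.~Chen, X.~Sun, and S.-H. Teng. Quantum separation of local search and fixed point computation. \emph{Algorithmica}, 56(3), 2010.

\bibitem[FGG+26]{F26} N.~Fleming, M.~G\"o\"os, Z.~Guan, O.~Korten, D.~Mitropolsky, T.~Pitassi, A.~Riazanov, D.~Sokolov, T.~Yang, and W.~Yuan. TFNP in the random oracle model. arXiv:2611.05308, 2026.

\bibitem[GGJL24]{GGJL24} M.~G\"o\"os, T.~Gur, S.~Jain, and J.~Li. Quantum communication advantage in TFNP. arXiv:2411.03296, 2024.

\bibitem[GGR11]{GGR11} P.~Gopalan, V.~Guruswami, and P.~Raghavendra. List decoding tensor products and interleaved codes. \emph{SIAM J. Comput.}, 40(5), 2011.

\bibitem[GKP19]{GKP19} A.~Ganor, Karthik C.~S., and D.~P\'alv\"olgyi. On communication complexity of fixed point computation. arXiv:1909.10958, 2019.

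\bibitem[GM81]{GM81} A.~M. Garsia and S.~C. Milne. A Rogers--Ramanujan bijection. \emph{J. Combin. Theory Ser. A}, 31(3), 1981.

\bibitem[GPW17]{GPW17} M.~G\"o\"os, T.~Pitassi, and T.~Watson. Query-to-communication lifting for BPP. In \emph{FOCS}, 2017.

\bibitem[GR18]{GR18} M.~G\"o\"os and A.~Rubinstein. Near-optimal communication lower bounds for approximate Nash equilibria. In \emph{FOCS}, 2018.

\bibitem[HPV89]{HPV89} M.~D. Hirsch, C.~H. Papadimitriou, and S.~A. Vavasis. Exponential lower bounds for finding Brouwer fix points. \emph{J. Complexity}, 5(4), 1989.

\bibitem[JKKZ21]{JKKZ21} R.~Jawale, Y.~T. Kalai, D.~Khurana, and R.~Zhang. SNARGs for bounded depth computations and PPAD hardness from sub-exponential LWE. In \emph{STOC}, 2021.

\bibitem[Kir34]{K34} M.~Kirszbraun. \"Uber die zusammenziehende und Lipschitzsche Transformationen. \emph{Fund. Math.}, 22, 1934.

\bibitem[NN93]{NN93} J.~Naor and M.~Naor. Small-bias probability spaces: efficient constructions and applications. \emph{SIAM J. Comput.}, 22(4), 1993.

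\bibitem[Pap94]{P94} C.~H. Papadimitriou. On the complexity of the parity argument and other inefficient proofs of existence. \emph{J. Comput. Syst. Sci.}, 48(3), 1994.

\bibitem[RSS17]{RSS17} A.~Rosen, G.~Segev, and I.~Shahaf. Can PPAD hardness be based on standard cryptographic assumptions? In \emph{TCC}, 2017.

\bibitem[Rub16]{R16} A.~Rubinstein. Settling the complexity of computing approximate two-player Nash equilibria. In \emph{FOCS}, 2016.

\bibitem[RW16]{RW16} T.~Roughgarden and O.~Weinstein. On the communication complexity of approximate fixed points. In \emph{FOCS}, 2016.

\bibitem[YZ24]{YZ24} T.~Yamakawa and M.~Zhandry. Verifiable quantum advantage without structure. \emph{J. ACM}, 71(3), 2024.

\bibitem[Zha19]{Z19} M.~Zhandry. How to record quantum queries, and applications to quantum indifferentiability. In \emph{CRYPTO}, 2019.

\end{thebibliography}

\end{document}
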